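\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\sE}{\mathsf E}

\title[FPP on RGGs: the exponents $1/3$ and $2/3$]{Cube-Root Fluctuation Bounds for FPP on Random Geometric Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study first-passage percolation on a supercritical random geometric graph in $\R^d$, $d\ge2$, with positive i.i.d.\ passage times that have an exponential moment. We prove that, up to logarithmic factors, the first-passage time over a distance $n$ deviates from its linear approximation by at most $n^{1/3}$, and geodesics deviate from straight segments by at most $n^{2/3}$. These are the exponents that Kardar--Parisi--Zhang theory predicts for the plane. The main step is a diffusive bound on transverse increments, obtained by integrating by parts along rotations of the Poisson process.
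\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the size of the fluctuations in first-passage percolation (FPP) on random geometric graphs (RGGs). Coletti et al.~\cite{CLHJV} proved a shape theorem for this model, and de Lima and Valesin~\cite{LV} made it quantitative. Over a distance $n$, the first-passage time is expected to fluctuate by $n^\chi$ and the geodesic to wander by $n^\xi$. In this language, \cite{LV} gives $\chi\le1/2$ and $\xi\le3/4$, while the prediction for $d=2$ is $\chi=1/3$ and $\xi=2/3$ \cite{HHF,KPZ}. We prove that $\chi\le1/3$ and $\xi\le2/3$ in every dimension.

On $\Z^d$, Kesten~\cite{Kesten} showed that the variance is $O(n)$, and Benjamini, Kalai and Schramm~\cite{BKS} gained a logarithm. Howard and Newman~\cite{HN} obtained the bounds $1/2$ and $3/4$ for Euclidean FPP. For isotropic Riemannian models, Basu, Sidoravicius and Sly~\cite{BSS1,BSS2} (in the plane) and Armstrong and Bou-Rabee~\cite{AB} (in all dimensions) recently reached $\chi\le1/2-\varepsilon$ for a small unspecified $\varepsilon>0$. The value $1/3$ is known for exactly solvable directed models; see for instance \cite{Johansson,BCS}. We know of no earlier bound with this exponent for an isotropic FPP model.

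The model is as follows. Let $d\ge2$ and let $V$ be a Poisson point process of intensity $\lambda>0$ on $\R^d$. The graph $\G$ joins two points of $V$ when their Euclidean distance is at most $r$. We take $r$ above the critical radius $r_c(\lambda)$, so that $\G$ has a unique infinite component $\Hh$. Given $\G$, the edges carry independent copies $\tau_e$ of a random variable $\tau\ge0$, and a path $\pi$ has passage time $\tau(\pi):=\sum_{e\in\pi}\tau_e$. Write $q(x)$ for the vertex of $\Hh$ nearest to $x\in\R^d$. The first-passage time $T(x,y)$ is the infimum of $\tau(\pi)$ over paths from $q(x)$ to $q(y)$, and a path attaining it is a \emph{geodesic from $x$ to $y$}. With $o$ the origin, put $T(x):=T(o,x)$ and $H_t:=\{x\in\R^d:T(x)\le t\}$.

Our assumptions are exactly those of \cite{LV}:
\begin{itemize}
\item[$(A_1)$] $\p(\tau=0)=0$;
\item[$(A_2)$] $\E[e^{\eta\tau}]<\infty$ for some $\eta>0$.
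\end{itemize}
Atoms are allowed, so the graph distance ($\tau\equiv1$) is included. It is shown in \cite{LV} that $H_t/t$ approaches a Euclidean ball $B(o,\varphi)$, with $0<\varphi<\infty$, at rate $t^{-1/2}\log t$. Our first result improves the exponent.

\begin{theorem}[Quantitative shape theorem]\label{thm:shape}
Let $d\ge2$, $\lambda>0$ and $r>r_c(\lambda)$, and assume $(A_1)$ and $(A_2)$. There is $C>0$ such that, almost surely, for all large $t$,
\[
\Big(1-\frac{\log^Ct}{t^{2/3}}\Big)B(o,\varphi)\subseteq\frac1tH_t\subseteq\Big(1+\frac{\log^Ct}{t^{2/3}}\Big)B(o,\varphi).
\]
\end{theorem}

The hypotheses of Theorem~\ref{thm:shape} remain in force throughout. The theorem rests on the next two statements.

\begin{theorem}[Moderate deviations on the cube-root scale]\label{thm:dev}
There are $C,c>0$ such that, for $\|x\|$ large enough and all $\ell\ge\log^2\|x\|$,
\[
\p\big(|T(x)-\E[T(x)]|>\ell^C\|x\|^{1/3}\big)\le e^{-c\ell}.
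\]
\end{theorem}

\begin{theorem}[Expectation and variance]\label{thm:var}
There is $C>0$ such that, for $\|x\|$ large enough,
\[
0\le\E[T(x)]-\frac{\|x\|}{\varphi}\le\|x\|^{1/3}\log^C\|x\|
\quad\text{and}\quad
\operatorname{Var}T(x)\le\|x\|^{2/3}\log^C\|x\|.
\]
\end{theorem}

The exponent $1/3$ comes from the following estimate. It says that, along a sphere centred at the origin, $T$ varies no faster than a random walk, up to logarithms.

\begin{theorem}[Diffusive bound on transverse increments]\label{thm:inc}
There are $C,c>0$ such that, for $\|x\|=\|x'\|$ large enough and all $\ell\ge\log^2\|x\|$,
\[
\p\big(|T(x)-T(x')|>\ell^C\sqrt{1+\|x-x'\|}\,\big)\le e^{-c\ell}.
\]
\end{theorem}

The idea of the proof is that moving $x'$ along a circle amounts to rotating every Poisson point. Mecke's formula and an integration by parts then express the growth rate of $\operatorname{Var}(T(x')-T(x))$ as an integral over the position $z$ of one added point. The integrand vanishes unless both geodesics use $z$ and moving $z$ changes the \emph{difference} of their passage times. A stretch on which the geodesics are apart therefore contributes nothing, and neither does a stretch that they share. Only the places where the added point could make them merge remain, and a local surgery shows that there are polylogarithmically many of these on average.

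Now suppose that passage times over a distance $n$ fluctuate by at most $\sigma$. Geodesics then wander by at most $W\approx\sqrt{n\sigma}$, so translating both endpoints sideways by a few times $W$ produces an essentially independent passage time. By Theorem~\ref{thm:inc}, this changes the passage time by at most about $\sqrt W$. We may thus replace $\sigma$ by $(n\sigma)^{1/4}$, and iteration leads to $n^{1/3}$.

That diffusive increments should force the exponent $1/3$ goes back to Huse, Henley and Fisher~\cite{HHF}; see \cite{AK,Gangopadhyay} for conditional results about such increments. Our integration by parts is inspired by a Gaussian one of Gu and Quastel~\cite{GQ} for the KPZ equation, in which two polymers stop contributing once they meet. Related identities for solvable models appear in \cite{GQX,RSZZ}. One step of the surgery is a modification argument in the style of van den Berg and Kesten~\cite{BK}. The passage from concentration to bounds on the expectation and on the wandering follows \cite{NP,HN,LV}. What is new here is the Poisson identity (Lemma~\ref{lem:ibp}) and the count of the places that contribute to it (Proposition~\ref{prop:forks}). Neither needs planarity, directed paths or uniqueness of geodesics.

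We prove upper bounds only. They are conjectured to be sharp up to the logarithms for $d=2$, but not for $d\ge3$. Our identity involves a signed quantity, and we do not obtain the matching planar lower bound. The method needs a continuous symmetry, so it does not apply to $\Z^d$.

We turn to geodesics. Let $\overline{xy}$ be the segment from $x$ to $y$, let $\overline\gamma$ be the polygonal line through the vertices of a path $\gamma$, and let $d_H$ be the Hausdorff distance.

\begin{theorem}[Fluctuations of geodesics]\label{thm:geo}
There are $C,c>0$ such that, if $n=\|x-y\|$ is large enough and $\log^2n\le\ell\le n$, then
\[
\p\big(d_H(\overline\gamma,\overline{xy})\le\ell^Cn^{2/3}\text{ for every geodesic $\gamma$ from $x$ to $y$}\big)\ge1-e^{-c\ell}.
\]
\end{theorem}

A semi-infinite geodesic is an infinite path $(q_0,q_1,\dots)$ all of whose initial segments are geodesics. Almost surely, each one has an asymptotic direction $\lim_kq_k/\|q_k\|$ \cite[Corollary~1.6]{LV}. We obtain a rate for this limit.

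\begin{corollary}\label{cor:rays}
There is $C>0$ such that, almost surely, every semi-infinite geodesic $(q_0,q_1,\dots)$, with asymptotic direction $\hat x$, satisfies
\[
\Big\|\frac{q_k}{\|q_k\|}-\hat x\Big\|\le\frac{\log^C\|q_k\|}{\|q_k\|^{1/3}}\quad\text{for all large }k.
\]
\end{corollary}

\subsection{Notation.}
Rescaling space, we take $r=1$. The balls $B(x,s)$ are closed and Euclidean, and $\mathbf e$ is a fixed unit vector. Paths are self-avoiding, while walks need not be. For a path $\pi$, we write $\pi[u,v]$ for its part between $u$ and $v$, and $\operatorname{len}(\pi)$ for the Euclidean length of $\overline\pi$. The minimum of the empty set is $\infty$. Constants depend only on $d$, $\lambda$, $r$ and the law of $\tau$, and the positive constants $C,c$ may change from line to line. We use a parameter $K$, which should be thought of as $\log^2n$. The constant $K_0$ is taken large enough for every inequality in which we assume $K\ge K_0$.

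\subsection{Organization of the paper.}
Section~\ref{sec:basic} collects the percolation estimates that we need. Section~\ref{sec:approx} introduces finite-volume passage times and states the counting bound. Section~\ref{sec:inc} deduces Theorem~\ref{thm:inc} from that bound, which is proved in Section~\ref{sec:forks}. Theorems~\ref{thm:dev}, \ref{thm:var} and \ref{thm:shape} are proved in Sections~\ref{sec:dev}, \ref{sec:var} and \ref{sec:shape}, and geodesics are treated in Section~\ref{sec:geo}.

\section{Basic estimates for random geometric graphs and first-passage times}\label{sec:basic}

Let $\p_v$ and $\p_{u,v}$ denote the law of the model with the indicated points added to $V$, and put $\nu(t):=\E[T(t\mathbf e)]$. The following facts are contained in \cite[Proposition~2.1, Lemmas~2.3--2.5 and Theorem~1.3]{LV}, and build on \cite{PP,YCG,CLHJV}.

\begin{lemma}\label{lem:input}
There are $C,c,\beta>0$ such that the following hold for all $t>0$.
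\begin{itemize}
\item[(a)] $\p(\|q(o)\|>t)\le Ce^{-ct}$.
\item[(b)] The $\p_v$-probability that the component of $v$ is finite and not contained in $B(v,t)$ is at most $Ce^{-ct}$.
\item[(c)] If $t>\beta\|u-v\|$, then $\p(T(u,v)\ge t)\le Ce^{-ct}$. The same bound holds for the $\p_{u,v}$-probability that $u$ and $v$ are connected and every path between them has passage time at least $t$.
\item[(d)] $\nu(s)/s\to1/\varphi$ as $s\to\infty$.
\end{itemize}
\end{lemma}

The triangle inequality for $T$ shows that $\nu$ is subadditive. Together with (c) and (d), it gives
\begin{equation}\label{eq:nu}
\nu(t)\ge t/\varphi,\qquad|\nu(s)-\nu(t)|\le C(1+|s-t|),\qquad\E[T(x)^4]\le C(1+\|x\|)^4.
\end{equation}
Let $b\ge0$ be the infimum of the support of $\tau$. Given $n$, we write $\Lambda:=B(o,n^2)$.

\begin{lemma}\label{lem:good}
There are $\kappa,C_1,C,c>0$ such that, for $2\le K\le n$, the event $\sE=\sE_{n,K}$ on which the following properties hold has probability at least $1-n^Ce^{-cK}$:
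\begin{itemize}
\item[(E1)] $\|q(u)-u\|\le K$ and $|V\cap B(u,1)|\le K$ for all $u\in2\Lambda$;
\item[(E2)] every finite component that meets $2\Lambda$ has Euclidean diameter at most $K$;
\item[(E3)] $T(u,v)\le C_1(K+\|u-v\|)$ for all $u,v\in2\Lambda$;
\item[(E4)] $\tau(\pi)\ge(b+\kappa)\operatorname{len}(\pi)-K$ for every path $\pi$ that starts in $2\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
For (E1), use Lemma~\ref{lem:input}(a), Poisson tails and a union bound over unit cubes. For (E2), use Lemma~\ref{lem:input}(b) and Mecke's formula. For (E3), apply Lemma~\ref{lem:input}(c) and Mecke's formula to the pairs of vertices in $3\Lambda$, and then use (E1).

For (E4), note that $(A_1)$ gives $b\|z\|-\tau<0$ almost surely whenever $\|z\|<1$. By dominated convergence we can choose $s\ge1$, and then $\kappa>0$, such that
\[
\lambda\int_{B(o,1)}\E\big[e^{s((b+\kappa)\|z\|-\tau)}\big]\,dz\le\frac12.
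\]
By Mecke's formula, the sum of $e^{s((b+\kappa)\operatorname{len}(\pi)-\tau(\pi))}$ over all paths starting in $2\Lambda$ has expectation at most $\lambda\operatorname{vol}(2\Lambda)\sum_{k\ge0}2^{-k}$. This sum exceeds $e^{sK}$ if (E4) fails, so Markov's inequality applies.
\end{proof}

\begin{lemma}\label{lem:cons}
On $\sE$, the following hold for all $u,v\in\Lambda$.
\begin{itemize}
\item[(a)] $T(u,v)\ge c\|u-v\|-CK$. Geodesics from $u$ to $v$ exist, and their Euclidean length is at most $C(K+\|u-v\|)$.
\item[(b)] If $u$ and $v$ are the endpoints of a path $\pi$ of $\G$, then $\tau(\pi)\ge T(u,v)-CK$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from (E1), (E3) and (E4), since only finitely many paths of bounded length start at $q(u)$. Part (b) is clear if $\pi$ lies in $\Hh$. Otherwise $T(u,v)\le2C_1K$ by (E2) and (E3).
\end{proof}

\section{Approximation of first-passage times and forks}\label{sec:approx}

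In this section and in Section~\ref{sec:forks}, we fix $K_0\le K\le n^{1/4}$ and points $x_1,x_2$ of norm $n$. Put $x_0:=o$ and $B_j:=B(x_j,K)$ for $j=0,1,2$.

Let $\omega$ be the weighted subgraph of $\G$ induced on $V\cap\Lambda$. For a vertex $v$ of $\omega$, for $j\in\{0,1,2\}$ and for $i\in\{1,2\}$, define
\begin{align*}
S_j(v)&:=\min\{\tau(\pi):\pi\text{ is a path of $\omega$ from $B_j$ to $v$}\},\\
F_i&:=\min\{\tau(\pi):\pi\text{ is a path of $\omega$ from $B_i$ to $B_0$}\}.
\end{align*}
Set $X:=(F_2\wedge n^2)-(F_1\wedge n^2)$, and $D(v):=S_2(v)-S_1(v)$ when both terms are finite.

\begin{lemma}\label{lem:approx}
On $\sE$, the following hold.
\begin{itemize}
\item[(a)] Every geodesic between two points of $B(o,n^{3/2})$ is a path of $\omega$. In particular, $S_j(v)\le T(x_j,v)$ for $v\in\Hh\cap B(o,n^{3/2})$.
\item[(b)] Let $\omega'$ be obtained from $\omega$ by deleting vertices, and by adding vertices in at most two balls of radius at most $K$ contained in $\Lambda$, with arbitrary nonnegative weights on the new edges. Then every path of $\omega'$ from $u$ to $v$ has passage time at least $T(u,v)-CK$.
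\item[(c)] $T(x_i)-CK\le F_i\le T(x_i)\le Cn$ for $i=1,2$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:cons}(a) and $q(x_j)\in B_j$. For (b), enlarge both radii by $1$. Follow the path, and whenever it meets one of the enlarged balls, skip to its last visit to that ball. What remains is at most three subpaths, which use only edges of $\omega$ and are separated by gaps of Euclidean length at most $CK$. Apply Lemma~\ref{lem:cons}(b) to the subpaths, (E3) to the gaps, and the triangle inequality. Part (c) follows from (a), (b) and (E3).
\end{proof}

The next definition describes the places where one added point could make the optimal paths from $B_1$ and $B_2$ merge. Let $\varrho:=2+\sqrt d$. A site $y\in\Z^d$ is a \emph{fork} if $\|y-x_j\|\ge K^3$ for $j=0,1,2$, and there are vertices $a_0,a_1,a_2\in B(y,\varrho)$ of $\omega$, at which $S_0,S_1,S_2$ are finite, such that
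\begin{equation}\label{eq:fork}
S_i(a_i)+S_0(a_0)\le F_i\quad(i=1,2)\qquad\text{and}\qquad D(a_1)>D(a_2).
\end{equation}
On $\sE$, these three vertices belong to $\Hh$ by (E2). Moreover, Lemmas~\ref{lem:cons} and \ref{lem:approx}(c), together with (E3), show that a fork satisfies
\begin{equation}\label{eq:near}
T(x_i,y)+T(y,o)\le T(x_i)+CK\quad(i=1,2)\qquad\text{and}\qquad\|y\|\le Cn.
\end{equation}

\begin{proposition}\label{prop:forks}
Let $N$ be the number of forks. If $\Phi:\R\to[0,1]$ satisfies $\Phi(s+t)\le e^{|t|/K}\Phi(s)$ for all $s,t$, then
\[
\E[\Phi(X)N\mathbf 1_{\sE}]\le K^C\,\E[\Phi(X)]+n^Ce^{-cK}.
\]
\end{proposition}

We first show how the proposition is used, and prove it in Section~\ref{sec:forks}.

\section{Transverse increments of first-passage times}\label{sec:inc}

In this section every pair $\{u,v\}$ of points of $V\cap\Lambda$, adjacent or not, carries an independent copy $\tau_{uv}$ of $\tau$, and $\omega$ includes all these marks. For $z\in\Lambda$, let $\omega^z$ be $\omega$ with one more point, placed at $z$. The new marks are independent copies of $\tau$, the same for every $z$.

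Let $\mathcal R_\theta$ be the rotation by the angle $\theta$ in a fixed two-dimensional subspace. For a Lipschitz function $\psi$ on $\Lambda$, the derivative $\partial\psi(z):=\frac{d}{d\theta}\psi(\mathcal R_\theta z)|_{\theta=0}$ exists almost everywhere. Since rotations preserve $\Lambda$ and Lebesgue measure,
\begin{equation}\label{eq:div}
\int_\Lambda\partial\psi(z)\,dz=0.
\end{equation}

\begin{lemma}\label{lem:ibp}
Let $G$ be a bounded function of the marked configuration which, for fixed marks, is Lipschitz in the position of each point, with a deterministic constant. Put $G_\theta(\omega):=G(\mathcal R_{-\theta}\omega)$ and $Z_\theta:=G_\theta-G$, and let
\[
g_1(z):=G(\omega)-G(\omega^z),\qquad g_2(z):=G_\theta(\omega)-G_\theta(\omega^z),\qquad Y(z):=Z_\theta(\omega^z).
\]
For $\Phi\in C^2(\R)$, the function $\theta\mapsto\E[\Phi(Z_\theta)]$ is Lipschitz, and for almost every $\theta$,
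\begin{equation}\label{eq:ibp}
\frac{d}{d\theta}\E[\Phi(Z_\theta)]=-\lambda\,\E\int_\Lambda(g_1\wedge g_2)\,\Phi''(Y)\,\partial Y\,dz.
\end{equation}
\end{lemma}

\begin{proof}
Condition on the number of points and on the marks, so that the positions are independent and uniform in $\Lambda$. By Rademacher's theorem, $\frac{d}{d\theta}G_\theta=-\sum_v\partial_vG_\theta$ for almost all positions and angles, where $\partial_v$ is $\partial$ acting on the position of the point $v$. This derivative is bounded by a deterministic multiple of $|V\cap\Lambda|$, which gives the Lipschitz property. By Fubini's theorem and Mecke's formula, for almost every $\theta$,
\[
\frac{d}{d\theta}\E[\Phi(Z_\theta)]=-\E\Big[\Phi'(Z_\theta)\sum_v\partial_vG_\theta\Big]=\lambda\,\E\int_\Lambda\Phi'(Y)\,\partial g_2\,dz.
\]
Since $Y=Z_\theta(\omega)+g_1-g_2$, we have $g_2=(g_1\wedge g_2)+(Z_\theta(\omega)-Y)_+$. The number $Z_\theta(\omega)$ does not depend on $z$, so almost everywhere
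\[
\Phi'(Y)\,\partial(Z_\theta(\omega)-Y)_+=-\partial\big[\Phi(Y\wedge Z_\theta(\omega))\big].
\]
This term integrates to zero by \eqref{eq:div}. For the remaining term, apply \eqref{eq:div} to $\psi=(g_1\wedge g_2)\Phi'(Y)$.
\end{proof}

Theorem~\ref{thm:inc} is the case $n=\|x\|$, $K=\ell$ of the following statement.

\begin{proposition}\label{prop:inc}
For $n\ge2$, $K\ge K_0$ and $\|x\|=\|x'\|\le n$,
\[
\p\big(|T(x)-T(x')|>K^C\sqrt{1+\|x-x'\|}\,\big)\le n^Ce^{-cK}.
\]
\end{proposition}

\begin{proof}
If $\|x\|<K^4$, then $\p(T(x)\vee T(x')\ge K^5)\le Ce^{-cK}$ by Lemma~\ref{lem:input}(c). We may therefore assume that $n=\|x\|\ge K^4$. Choose the plane of rotation so that $x'=\mathcal R_{\theta_*}x$ with $\theta_*\in[0,\pi]$; then $n\theta_*\le2\|x-x'\|$. For $\theta\in[0,\theta_*]$, we use the notation of Section~\ref{sec:approx} with $x_1=x$ and $x_2=\mathcal R_\theta x$.

\smallskip
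\emph{Step 1: a Lipschitz version of $F_i$.} Let $\epsilon:=n^{-2}e^{-K}$. Define the weights of \emph{links} by
\[
w(u,v):=\tau_{uv}+\epsilon^{-1}(\|u-v\|-1)_+,\qquad w_j(u):=\epsilon^{-1}(\|u-x_j\|-K)_+.
\]
For $i=1,2$, put
\[
G^{(i)}:=n^2\wedge\min\Big\{w_i(v_0)+\sum_{k=1}^mw(v_{k-1},v_k)+w_0(v_m)\Big\},
\]
where the minimum is over finite sequences of distinct points of the configuration. Lemma~\ref{lem:ibp} applies to $G=G^{(1)}$, and $G_\theta=G^{(2)}$. Adding a point cannot increase $G^{(i)}$, so $0\le g_i\le n^2$.

Let $\sE'$ be the event that $\sE$ occurs, that no two points of $\omega$ are at a distance in $(1,1+e^{-K}]$, and that no point is at a distance in $(K,K+e^{-K}]$ from some $x_j$. By Mecke's formula, $\p(\sE')\ge1-n^Ce^{-cK}$. On $\sE'$, every link of $\omega$ in which the term with $\epsilon^{-1}$ is nonzero has weight above $n^2$. Hence $G^{(i)}=F_i$ and $Z_\theta=X$ on $\sE'$.

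\smallskip
\emph{Step 2: the size of the integrand.} Suppose that $\sE'$ occurs and $g_i(z)>0$. An optimal sequence for $G^{(i)}(\omega^z)$ contains $z$. The two links at $z$ have weight below $n^2$, so they span distances of at most $K+1$. The rest of the sequence consists of at most two paths of $\omega$. By Lemma~\ref{lem:cons}(b) and (E3), their total passage time is at least $T(x_i)-CK\ge F_i-CK$. It follows that $g_i(z)$ and the weights of both links at $z$ are at most $CK$. Also, $\|z\|\le Cn$ by (E4). Thus, on $\sE'$,
\begin{equation}\label{eq:size}
g_1,g_2\le CK,\qquad|Y-X|\le CK,\qquad|\partial Y|\le Cn\|\nabla Y\|\ \text{ a.e.\ on }\{g_1>0\}.
\end{equation}

The function $z\mapsto G^{(i)}(\omega^z)$ is a minimum of finitely many Lipschitz functions. Almost everywhere, its gradient equals that of any one which attains the minimum. Hence $\|\nabla g_i\|\le2/\epsilon$, and $\nabla g_i$ vanishes almost everywhere outside the shells
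\[
\{z:1\le\|z-v\|\le1+L\epsilon\}\quad(v\in V\cap\Lambda),\qquad\{z:K\le\|z-x_j\|\le K+L\epsilon\}.
\]
Here we may always take $L=n^2$, and on $\sE'$ we may take $L=CK$. Write $Q_y:=(y+[0,1)^d)\cap\Lambda$ for $y\in\Z^d$. By (E1),
\begin{equation}\label{eq:tv}
\int_{Q_y}\|\nabla Y\|\,dz\le CK^d\quad\text{on }\sE'.
\end{equation}
In all cases $\int_\Lambda\|\nabla Y\|\,dz\le n^C(1+|V\cap\Lambda|)$. So, if $|\Phi''|\le1$, the Cauchy--Schwarz inequality shows that the complement of $\sE'$ contributes at most $n^Ce^{-cK}$ to \eqref{eq:ibp}.

\smallskip
\emph{Step 3: only forks contribute.} Suppose that $\sE'$ occurs, that $\|y-x_j\|\ge K^3$ for all $j$, and that $(g_1\wedge g_2)\,\partial Y$ is not almost everywhere zero on $Q_y$. We claim that $y$ is a fork.

The gradient of a Lipschitz function vanishes almost everywhere on each level set. Hence there are $z_1,z_2\in Q_y\cap\{g_1\wedge g_2>0\}$ with $Y(z_1)>Y(z_2)$. Put
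\[
h_j(z):=\min_{v\in V\cap\Lambda}\{S_j(v)+w(v,z)\}.
\]
For $z\in\{z_1,z_2\}$ and $i=1,2$, splitting an optimal sequence at $z$ gives
\[
h_i(z)+h_0(z)=G^{(i)}(\omega^z)<F_i<n^2.
\]
(For the inequality ``$\ge$'' in this identity, concatenate two minimizers and erase loops.) Therefore $Y(z)=h_2(z)-h_1(z)$, and the vertices attaining $h_j(z)$ lie in $B(z,2)\subseteq B(y,\varrho)$.

Let $a_i$ attain $h_i(z_i)$ for $i=1,2$, and let $a_0$ minimize $S_0$ among the vertices in $B(y,\varrho)$. Then $S_i(a_i)+S_0(a_0)\le F_i$. By (E2), the three vertices lie in $\Hh$. Since $\|y\|\le Cn$, Lemma~\ref{lem:approx}(a) shows that $S_0,S_1,S_2$ are finite at them. Using $a_1$ as a competitor in $h_2(z_1)$, and $a_2$ as a competitor in $h_1(z_2)$, we get
\[
D(a_1)\ge Y(z_1)>Y(z_2)\ge D(a_2).
\]
This proves the claim.

\smallskip
\emph{Step 4: a differential inequality.} For $0<\alpha\le1/K$, let $\Phi(s):=(1+e^{K-\alpha s})^{-1}$. Then $0<\Phi<1$, $|\Phi''|\le\alpha^2\Phi$ and $\Phi(s+t)\le e^{\alpha|t|}\Phi(s)$. Put $f(\theta):=\E[\Phi(Z_\theta)]$. At most $CK^{3d}$ sites lie within distance $K^3$ of some $x_j$. Combining \eqref{eq:ibp}, \eqref{eq:size}, \eqref{eq:tv} and Step~3, we obtain
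\[
f'(\theta)\le C\alpha^2nK^{d+1}\,\E\big[\Phi(X)(K^{3d}+N)\mathbf 1_{\sE'}\big]+n^Ce^{-cK}.
\]
Now apply Proposition~\ref{prop:forks} and $\E[\Phi(X)]\le f(\theta)+\p((\sE')^c)$. There is a constant $C_2\ge2$, independent of $\alpha$, such that for almost every $\theta$,
\[
f'(\theta)\le\alpha^2nK^{C_2}f(\theta)+n^Ce^{-cK}.
\]
Choose $\alpha^{-2}=K^{C_2}(1+n\theta_*)$. Since $f(0)\le e^{-K}$, Gr\"onwall's inequality gives $f(\theta_*)\le n^Ce^{-cK}$. Hence
\[
\p(Z_{\theta_*}\ge K/\alpha)\le2f(\theta_*)\le n^Ce^{-cK}.
\]
On the event $\sE'$ for $\theta=\theta_*$, Lemma~\ref{lem:approx}(c) gives $T(x')-T(x)\le Z_{\theta_*}+CK$. This proves the bound for $T(x')-T(x)$. Exchanging $x$ and $x'$ completes the proof.
\end{proof}

\section{Counting the forks}\label{sec:forks}

We prove Proposition~\ref{prop:forks} by turning each fork, at polynomial cost in $K$, into a site of a kind that can occur only $K^C$ times.

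Suppose that $F_1,F_2<\infty$. For $i=1,2$, define the \emph{excess} of a vertex $v$ by
\[
\Delta_i(v):=S_i(v)+S_0(v)-F_i\in[0,\infty].
\]
Say that $v$ has \emph{type} $1$ if $\Delta_1(v)<\Delta_2(v)$, and type $2$ if $\Delta_2(v)<\Delta_1(v)$. Along a path realizing $S_i(v)$, the function $S_i$ increases by exactly the passage time, and $S_{3-i}$ increases by at most that much. Therefore,
\begin{equation}\label{eq:hered}
\text{if $v$ has type $i$, so does every vertex of a path realizing $S_i(v)$.}
\end{equation}
Define nonincreasing functions $\psi_1,\psi_2:\R\to[0,K^3]$ by
\[
\psi_i(t):=K^3\wedge\min\{\Delta_i(v):v\text{ has type $i$ and }S_0(v)\le t\}.
\]
A site $y\in\Z^d\cap\Lambda$ is \emph{marked} if $F_1,F_2<\infty$ and there are $i\in\{1,2\}$ and a vertex $u\in B(y,K^3)$, lying on every path that realizes $F_1$, such that
\begin{equation}\label{eq:drop}
\psi_i(t-K^3)\ge\psi_i(t+K^3)+1
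\end{equation}
holds with $t=S_0(u)$.

\begin{lemma}\label{lem:marked}
On $\sE$, at most $K^C$ sites are marked.
\end{lemma}

\begin{proof}
Fix $i$. Since $\psi_i$ is monotone with values in $[0,K^3]$, a $2K^3$-separated set of solutions of \eqref{eq:drop} has at most $K^3$ elements. So all solutions are covered by at most $K^3$ intervals of length $4K^3$.

Fix a path $\gamma$ realizing $F_1$. For $u,u'\in\gamma$ we have $\tau(\gamma[u,u'])=|S_0(u)-S_0(u')|$. By (E4), the vertices of $\gamma$ at which $S_0$ lies in one of these intervals form a set of diameter at most $CK^3$. Every marked site is within distance $K^3$ of such a set.
\end{proof}

Quantities computed in configurations $\omega^+$ and $\omega^*$ will carry the corresponding superscript. The letter $T$ always refers to the original graph.

\begin{lemma}\label{lem:surgery}
For each $y\in\Z^d\cap B(o,n^{3/2})$, there is a configuration $\omega^*$ with the law of $\omega$, built from $\omega$ and independent randomness, with the following property. On the event $\sE\cap\{y\text{ is a fork}\}$, conditionally on the original weighted graph, with probability at least $K^{-C}$ the site $y$ is marked in $\omega^*$ and $|X^*-X|\le CK$.
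\end{lemma}

\begin{proof}
To \emph{resample} a ball $U\subseteq\Lambda$ at rate $s\in(0,1)$, delete each vertex in $U$ independently with probability $s$, add an independent Poisson process of intensity $s\lambda$ on $U$, and give fresh weights to the new edges. This preserves the law of $\omega$.

We use the rates $1/K$ and $1-1/K$, in balls of bounded radius. By (E1), such a ball contains at most $CK$ vertices. At rate $1/K$, all of them survive with probability at least $c$. At rate $1-1/K$, exactly two prescribed ones survive with probability at least $cK^{-2}$. At either rate, given a bounded number of balls of radius at least $K^{-2}/2$ inside $U$, with probability at least $K^{-C}$ the new vertices consist of one point for each of these balls, lying in that ball.

Let $\omega^+$ be obtained from $\omega$ by resampling $B(y,\varrho+1)$ at rate $1/K$. Let $R$ be a constant, to be fixed in Step~2. Choose, independently and uniformly,
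\[
\zeta\in\Z^d\cap B(y,4K^2)\qquad\text{and}\qquad\rho\in\{2R+jK^{-2}:j\in\Z,\ 1\le j\le K^2\}.
\]
Let $\omega^*$ be obtained from $\omega^+$ by resampling $U:=B(\zeta,\rho)$ at rate $1-1/K$. Then $\omega^*$ has the law of $\omega$.

Assume now that $\sE$ occurs and that $y$ is a fork, with $a_0,a_1,a_2$ as in \eqref{eq:fork}. Steps 1 and 2 describe an outcome of conditional probability at least $K^{-C}$. Steps 3--5 show that it has the required properties.

\smallskip
\emph{Step 1: a hub at $y$.} Fix a set $\Xi\subseteq B(y,\varrho)$, of cardinality depending only on $d$, that comes within $1/4$ of every point of this ball. We require that the first resampling deletes nothing and adds a set $I$ made of one vertex within $1/4$ of each point of $\Xi$. Then $I$ is connected, and each $a_j$ has a neighbour in $I$. We also require that all new edges inside $I\cup\{a_0,a_1,a_2\}$ have weight at most $b+1$. Any two vertices of this set are then joined, within the set, by a path of passage time at most
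\[
A:=(|\Xi|+1)(b+1).
\]
We claim that
\begin{equation}\label{eq:hub}
S_i^+(h)+S_0^+(a_0)\le F_i^++2A\qquad\text{for }h\in I,\ i=1,2.
\end{equation}
If $F_i^+=F_i$, this follows from \eqref{eq:fork}, because $S_i^+(h)\le S_i(a_i)+A$. Otherwise a path realizing $F_i^+$ visits some $h'\in I$, and we connect $h'$ to $h$ and to $a_0$.

\smallskip
\emph{Step 2: a fast wire beyond the hub.} Put $M:=3A+1$, and fix $R\ge4+\sqrt d$ such that $\kappa R/2\ge M+4b+6$. Let $\pi$ be a path of $\omega^+$ from $a_0$ to $B_0$ realizing $S_0^+(a_0)$. It has a subpath in the annulus $\{z:K^2\le\|z-y\|\le3K^2\}$ whose endpoints are at least $K^2$ apart. This subpath is a path of $\omega$. Choose successive vertices $u_0,\dots,u_m$ on it, with $R-1\le\|u_k-u_{k-1}\|\le R$ and $m\ge K^2/R-1$. By (E4),
\[
\sum_{k=1}^m\big(\tau(\pi[u_{k-1},u_k])-b\|u_k-u_{k-1}\|\big)\ge\kappa m(R-1)-K\ge m\kappa R/2.
\]
Fix $k$ for which the summand is at least $\kappa R/2$.

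Put $\delta:=K^{-2}$. We require that $\|\zeta-u_k\|\le\sqrt d$, and that no vertex lies in $U\setminus B(\zeta,\rho-\delta)$. Such a $\rho$ exists, since there are $\lfloor K^2\rfloor$ disjoint shells to choose from and at most $CK$ vertices in them. The ball $U$ contains $u_{k-1}$ and $u_k$. It is at distance at least $K^2/2$ from $y$ and from each $B_j$.

Let $u$ and $u'$ be the first and last vertices of $\pi$ in $U$. Every edge has weight at least $b$ times its length, so
\begin{equation}\label{eq:slow}
\tau(\pi[u,u'])\ge b\|u-u'\|+\kappa R/2.
\end{equation}
Let $\hat u$ and $\hat u'$ be the points of $B(\zeta,\rho-1-\delta/2)$ nearest to $u$ and $u'$. They are within $1-\delta/2$ of $u$ and $u'$ respectively, and $\|\hat u-\hat u'\|\le\|u-u'\|\le4R+2$. Divide the segment between them into $\lfloor\|u-u'\|\rfloor+2$ equal parts. Each part has length at most $1-1/(4R+3)$.

We require that the second resampling keeps only $u$ and $u'$ in $U$, and adds one vertex within $\delta/2$ of each division point, endpoints included. This creates a path from $u$ to $u'$ with at most $\|u-u'\|+4$ edges. We require that each of them has weight at most $b+1/R$. The new path then has passage time at most $b\|u-u'\|+4b+6$. The parts of $\pi$ before $u$ and after $u'$ survive, so \eqref{eq:slow} gives
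\begin{equation}\label{eq:gain}
S_0^*(a_0)\le S_0^+(a_0)-M\le S_0(a_0)-M.
\end{equation}
The vertices just added lie in $B(\zeta,\rho-1)$, so their only other neighbours are $u$ and $u'$. Erasing loops, we conclude that
\begin{equation}\label{eq:cut}
\begin{gathered}
\text{a walk of $\omega^*$ from $B_i$ to $B_0$ that avoids $u$ has passage time}\\
\text{at least $F_i^+$, and at least $F_i$ if it also avoids $I$.}
\end{gathered}
\end{equation}

\smallskip
\emph{Step 3: all optimal paths use $u$.} Apply Lemma~\ref{lem:approx}(b) to the parts of $\pi$ before and after $u$, and then Lemma~\ref{lem:approx}(a) to $a_0$. This gives
\[
T(y,u)+T(u,o)\le\tau(\pi)+CK\le T(y,o)+CK.
\]
With \eqref{eq:near} and Lemma~\ref{lem:cons}(a), we get for $i=1,2$
\begin{equation}\label{eq:down}
T(x_i,u)\ge T(x_i)-T(u,o)\ge T(x_i,y)+T(y,u)-CK\ge T(x_i,y)+cK^2.
\end{equation}
Paths realizing $S_i(a_i)$, or $S_i^+(h)$ with $h\in I$, have passage time at most $T(x_i,y)+CK$. By \eqref{eq:down} and Lemma~\ref{lem:approx}(b) they avoid $U$, so they survive in $\omega^*$. Hence \eqref{eq:hub} and \eqref{eq:gain} give, for $h\in I$,
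\begin{equation}\label{eq:hubstar}
S_i^*(h)+S_0^*(h)\le S_i^+(h)+A+S_0^+(a_0)-M\le F_i^+-1.
\end{equation}
In particular $F_i^*<F_i^+$. By \eqref{eq:cut}, every path realizing $F_1^*$ or $F_2^*$ contains $u$. So $\Delta_1^*(u)=\Delta_2^*(u)=0$, and $u$ has neither type in $\omega^*$. Lemma~\ref{lem:approx}(b,c) also gives
\begin{equation}\label{eq:change}
0\le F_i-F_i^*\le CK,\qquad\text{and hence}\qquad|X^*-X|\le CK.
\end{equation}

\smallskip
\emph{Step 4: some vertex near $y$ has a type in $\omega^*$.} For $i=1,2$, let $\pi_i$ be a path of $\omega$ from $B_i$ to $a_i$ realizing $S_i(a_i)$. Let $v_i$ be its first vertex in $B(y,K^2)$, and put $\ell_i:=\tau(\pi_i[v_i,a_i])$. Then $cK^2\le\ell_i\le CK^2$, by (E4), (E3) and Lemma~\ref{lem:approx}(a). Since $\pi_i$ survives,
\[
S_i^*(v_i)\le S_i(a_i)-\ell_i.
\]
On the other hand, we claim that for $j=1,2$,
\[
S_j^*(v_i)\ge S_j(a_i)-\ell_i.
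\]
Consider a path of $\omega^*$ from $B_j$ to $v_i$. If it is a path of $\omega$, extend it by $\pi_i[v_i,a_i]$ to obtain the bound. Otherwise it visits $I$ or $U$. By Lemma~\ref{lem:approx} and \eqref{eq:down}, its passage time is then at least $T(x_j,y)-CK\ge S_j(a_i)-CK\ge S_j(a_i)-\ell_i$. This proves the claim.

All of $S_0^*,S_1^*,S_2^*$ are finite at $v_1$ and $v_2$, because these vertices are connected to $I$. The last two displays and \eqref{eq:fork} give
\[
D^*(v_1)\ge D(a_1)>D(a_2)\ge D^*(v_2).
\]
Since $\Delta_2^*-\Delta_1^*=D^*-X^*$, either $v_1$ has type $1$ or $v_2$ has type $2$ in $\omega^*$. Fix $i$ such that $v_i$ has type $i$. By \eqref{eq:gain} and \eqref{eq:fork},
\begin{equation}\label{eq:vi}
S_i^*(v_i)+S_0^*(v_i)\le S_i(a_i)+A+S_0(a_0)-M\le F_i-1.
\end{equation}

\smallskip
\emph{Step 5: $y$ is marked in $\omega^*$.} All types now refer to $\omega^*$. If some $h\in I$ has type $i$, put $(v^\circ,F^\circ):=(h,F_i^+)$. Otherwise, put $(v^\circ,F^\circ):=(v_i,F_i)$. In both cases $v^\circ$ has type $i$, and \eqref{eq:hubstar} or \eqref{eq:vi} gives $\Delta_i^*(v^\circ)\le F^\circ-F_i^*-1$.

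Let $t:=S_0^*(u)$. By (E2) we have $u\in\Hh$, so the optimality of $\pi$ gives $\tau(\pi[a_0,u])\le T(a_0,u)\le CK^2$. This subpath survives in $\omega^*$. Hence $|S_0^*-t|\le CK^2<K^3$ on $I\cup\{v_i\}$. In particular,
\begin{equation}\label{eq:before}
\psi_i^*(t+K^3)\le F^\circ-F_i^*-1.
\end{equation}

Now let $v$ be any vertex of type $i$ with $S_0^*(v)\le t-K^3$. A path realizing $S_0^*(v)$ avoids $I\cup\{u\}$, where $S_0^*$ is larger. By \eqref{eq:hered}, a path realizing $S_i^*(v)$ avoids $u$, and in the second case it also avoids $I$. Applying \eqref{eq:cut} to the concatenation of these two paths, we get $\Delta_i^*(v)\ge F^\circ-F_i^*$. By \eqref{eq:change}, $F^\circ-F_i^*\le K^3$. Therefore
\[
\psi_i^*(t-K^3)\ge F^\circ-F_i^*.
\]
Together with \eqref{eq:before}, this gives \eqref{eq:drop} in $\omega^*$. As $u\in B(y,K^3)$ lies on every path realizing $F_1^*$, the site $y$ is marked.
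\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forks}]
If $|X^*-X|\le CK$, then $\Phi(X)\le e^C\Phi(X^*)$. Since $\omega^*$ has the law of $\omega$, Lemma~\ref{lem:surgery} gives, for $y\in\Z^d\cap B(o,n^{3/2})$,
\[
\E\big[\Phi(X)\mathbf 1_{\sE}\mathbf 1_{\{y\text{ is a fork}\}}\big]\le K^C\,\E\big[\Phi(X)\mathbf 1_{\{y\text{ is marked}\}}\big].
\]
By \eqref{eq:near}, no other site is a fork on $\sE$. Sum over $y$. The number of marked sites is at most $K^C$ on $\sE$, by Lemma~\ref{lem:marked}, and is always at most $n^C$. Lemma~\ref{lem:good} completes the proof.
\end{proof}

\section{Moderate deviations on the cube-root scale}\label{sec:dev}

For $n\ge2$ and $\sigma>0$, define
\[
p(n,\sigma):=\sup_{\|x\|\le n}\p\big(|T(x)-\nu(\|x\|)|>\sigma\big).
\]
We first record what concentration implies for $\nu$ and for geodesics. The arguments are those of \cite{NP,HN,LV}, with $\sigma$ left as a parameter.

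\begin{lemma}\label{lem:wander}
Let $K_0\le K\le n$ and $\sigma\ge K$. There is an event $\mathsf F\subseteq\sE_{n,K}$ with $\p(\mathsf F^c)\le n^C(p(4n,\sigma)+e^{-cK})$ such that the following hold.
\begin{itemize}
\item[(a)] If $\mathsf F$ is nonempty, then $\nu(s)+\nu(t)\le\nu(s+t)+C\sigma$ for all $s,t\ge0$ with $s+t\le2n$.
\item[(b)] On $\mathsf F$, for all $x\in B(o,n)$, every geodesic from $o$ to $x$ stays within distance $C\min\{\sqrt{n\sigma},K+\|x\|\}$ of $\overline{ox}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathsf F$ be the event that $\sE$ occurs and that $|T(u,v)-\nu(\|u-v\|)|\le\sigma$ for all $u,v\in\Z^d\cap2\Lambda$ with $\|u-v\|\le4n$. A union bound gives the estimate on $\p(\mathsf F^c)$. By (E3) and \eqref{eq:nu}, on $\mathsf F$ we have
\begin{equation}\label{eq:unif}
|T(u,v)-\nu(\|u-v\|)|\le C\sigma\qquad\text{for }u,v\in\Lambda,\ \|u-v\|\le3n.
\end{equation}

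(a) If $s\wedge t\le2K$, use \eqref{eq:nu}. Otherwise, take a configuration in $\mathsf F$ and a geodesic from $o$ to $x=(s+t)\mathbf e$. The open balls of radius $s$ about $o$ and of radius $t$ about $x$ are disjoint. Let $v$ be the last vertex of the longest initial part of the geodesic inside the first ball. Let $v'$ be the first vertex of its longest final part inside the second. Then $\|v\|\in[s-1,s]$, $\|v'-x\|\in[t-1,t]$ and $T(x)\ge T(o,v)+T(v',x)$. Apply \eqref{eq:unif} and \eqref{eq:nu}.

(b) The bound $C(K+\|x\|)$ follows from Lemma~\ref{lem:cons}(a) and (E1). Let $C'\ge2$ be a large constant. If $C'\sigma>n/2$, that bound already implies the other one, so assume that $C'\sigma\le n/2$.

Put $\Gamma(v):=\|v\|+\|v-x\|-\|x\|$. Along a geodesic from $o$ to $x$, this function starts at a value of at most $2K$ and changes by at most $2$ per step. If it ever exceeds $C'\sigma$, then $C'\sigma<\Gamma(v)\le n$ at some vertex $v$. We have $T(x)=T(o,v)+T(v,x)$. Using \eqref{eq:unif}, subadditivity, and then (a) with \eqref{eq:nu}, we obtain
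\begin{align*}
\nu(\|x\|)&\ge\nu(\|v\|)+\nu(\|v-x\|)-C\sigma\ge\nu(\|x\|+\Gamma(v))-C\sigma\\
&\ge\nu(\|x\|)+\Gamma(v)/\varphi-C\sigma.
\end{align*}
Here $C$ does not depend on $C'$, so this is impossible for large $C'$. Thus $\Gamma\le C'\sigma$ along the geodesic. By elementary geometry,
\[
\operatorname{dist}(v,\overline{ox})^2\le(\|x\|+\Gamma(v))^2-\|x\|^2\le3C'n\sigma.\qedhere
\]
\end{proof}

Proposition~\ref{prop:inc} now makes any concentration estimate improve itself.

\begin{lemma}\label{lem:rec}
There are $C_3\ge1$ and $c>0$ such that, for $n\ge2$ and $\sigma\ge K\ge K_0$,
\[
p\big(n,K^{C_3}(n\sigma)^{1/4}\big)\le n^{C_3}\big(p(4n,\sigma)+e^{-cK}\big).
\]
\end{lemma}

\begin{proof}
Fix $x$ with $\|x\|\le n$. If $\|x\|<K^4$, then $\p(|T(x)-\nu(\|x\|)|>K^5)\le Ce^{-cK}$ by Lemma~\ref{lem:input}(c) and \eqref{eq:nu}. So assume that $\|x\|\ge K^4$.

Let $W$ be the distance in Lemma~\ref{lem:wander}(b). We may assume that $W\ge K$, and we have $3W\le k\|x\|$ for a constant integer $k$. Choose $x'$ with $\|x'\|=\|x\|$ and $\langle x,x'\rangle\ge0$, at distance $3W/k$ from the line $\R x$. Put $v:=x'-x$, so that $\|v\|\le5W$.

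Proposition~\ref{prop:inc} compares $T(o,x)$ with $T(o,x')$. Since $o$ and $v$ are equidistant from $x'$, the same proposition, centred at $x'$, compares $T(o,x')$ with $T(v,x')=T(v,v+x)$. Repeating this $k$ times, we get
\begin{equation}\label{eq:translate}
\p\big(|T(x)-T(kv,kv+x)|>K^C\sqrt W\,\big)\le n^Ce^{-cK}.
\end{equation}

Let $\widetilde T$ be the least passage time of a path of $\G$ from $B(o,K)$ to $B(x,K)$ that stays within distance $W$ of $\overline{ox}$, truncated at $n^2$. On $\mathsf F$ we have $|\widetilde T-T(x)|\le CK$, by Lemmas~\ref{lem:wander}(b) and \ref{lem:cons}(b). Define $\widetilde T'$ in the same way for the segment translated by $kv$. The two segments lie on parallel lines at distance $3W$. Hence $\widetilde T$ and $\widetilde T'$ depend on disjoint regions, and they are independent.

By \eqref{eq:translate} and translation invariance,
\[
\p\big(|\widetilde T-\widetilde T'|>K^C\sqrt W\,\big)\le n^Ce^{-cK}+2\,\p(\mathsf F^c).
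\]
By independence, the same bound holds with $\widetilde T'$ replaced by some number $m\in[0,n^2]$. Therefore $\p(|T(x)-m|>\sigma')\le\delta$, where
\[
\sigma':=K^C\sqrt W\qquad\text{and}\qquad\delta:=n^C\big(p(4n,\sigma)+e^{-cK}\big).
\]
If $\delta\le n^{-4}$, then the Cauchy--Schwarz inequality and \eqref{eq:nu} give $|\nu(\|x\|)-m|\le\sigma'+C$. So, whatever the value of $\delta$,
\[
\p\big(|T(x)-\nu(\|x\|)|>2\sigma'+C\big)\le n^4\delta.
\]
Since $W\le C\sqrt{n\sigma}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dev}]
Fix $K\ge K_0$ and put $a:=2C_3+2$. For $j\ge0$, let
\[
\chi_j:=\tfrac13+\tfrac23\cdot4^{-j}\qquad\text{and}\qquad p_j(n):=p(n,K^an^{\chi_j}).
\]
Since $\chi_0=1$, Lemma~\ref{lem:input}(c) and \eqref{eq:nu} give $p_0(n)\le Ce^{-cK}$ for all $n\ge2$. Next, $\chi_{j+1}=(1+\chi_j)/4$, and so
\[
K^{C_3}\big(n\cdot K^a(4n)^{\chi_j}\big)^{1/4}\le K^an^{\chi_{j+1}}.
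\]
Lemma~\ref{lem:rec} therefore yields $p_{j+1}(n)\le n^{C_3}(p_j(4n)+e^{-cK})$. By induction, with $C\ge1$ and $c$ independent of $j$,
\[
p_j(n)\le C(4^jn)^{2C_3j}e^{-cK}\qquad\text{for all }j\ge0,\ n\ge2.
\]
For large $n$, take $j=\lceil\log_4\log n\rceil$. Then $n^{\chi_j}\le en^{1/3}$, and the prefactor is at most $\exp(C\log n\log\log n)$. Applying this with $4n$ in place of $n$, we find constants $C_4\ge1$ and $c>0$ such that
\begin{equation}\label{eq:final}
p(4n,K^{C_4}n^{1/3})\le e^{-cK}\qquad\text{for all large $n$ and all }K\ge\log^2n.
\end{equation}
Take $n=\|x\|$ and $K=\ell$.
\end{proof}

For large $n$ and $\log^2n\le K\le n$, let $\mathsf F_{n,K}$ be the event of Lemma~\ref{lem:wander} with $\sigma=K^{C_4}n^{1/3}$. By \eqref{eq:final},
\begin{equation}\label{eq:F}
\p(\mathsf F_{n,K})\ge1-e^{-cK}.
\end{equation}

\section{Bounds on the expectation and the variance}\label{sec:var}

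\begin{proof}[Proof of Theorem~\ref{thm:var}]
Let $n=\|x\|$ be large. Theorem~\ref{thm:dev} with $\ell=\log^2n$, the fourth moment bound in \eqref{eq:nu} and the Cauchy--Schwarz inequality give
\[
\operatorname{Var}T(x)\le n^{2/3}\log^Cn+Cn^2e^{-c\log^2n}.
\]
This proves the variance bound.

The lower bound on the expectation is in \eqref{eq:nu}. By \eqref{eq:F} and Lemma~\ref{lem:wander}(a), we have $2\nu(t)\le\nu(2t)+t^{1/3}\log^Ct$ for all large $t$. Apply this with $t=2^kn$, divide by $2^{k+1}$, and sum over $k\ge0$. By Lemma~\ref{lem:input}(d),
\[
\nu(n)-\frac n\varphi\le\sum_{k\ge0}2^{-k-1}(2^kn)^{1/3}\log^C(2^kn)\le C'n^{1/3}\log^Cn.\qedhere
\]
\end{proof}

\section{Speed of convergence in the shape theorem}\label{sec:shape}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Let $g(s):=s^{1/3}\log^Cs$, with $C$ large. By Theorems~\ref{thm:dev} and \ref{thm:var} and the Borel--Cantelli lemma, almost surely
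\begin{equation}\label{eq:as}
\big|T(x)-\|x\|/\varphi\big|\le g(\|x\|)
\end{equation}
for all but finitely many $x\in\Z^d$. Almost surely, $\sE_{n,\log^2n}$ also occurs for all large integers $n$. By (E3), after increasing $C$, the bound \eqref{eq:as} then holds for all $x\in\R^d$ outside a bounded set, and $T$ is bounded on that set.

The functions $s\mapsto s/\varphi\pm g(s)$ are eventually strictly increasing. For large $t$, the radii $s_\pm:=\varphi(t\pm g(2\varphi t))$ satisfy
\[
s_-/\varphi+g(s_-)\le t\le s_+/\varphi-g(s_+).
\]
Hence $B(o,s_-)\subseteq H_t\subseteq B(o,s_+)$ for all large $t$. Divide by $t$ and increase $C$.
\end{proof}

\section{Fluctuations of finite and semi-infinite geodesics}\label{sec:geo}

\begin{proof}[Proof of Theorem~\ref{thm:geo}]
By translation invariance, it suffices to consider geodesics from $o$ to $x$, with $n=\|x\|$. Suppose that $\mathsf F_{n,\ell}$ occurs, and let $\gamma$ be such a geodesic. By Lemma~\ref{lem:wander}(b) and convexity, $\overline\gamma$ lies within distance $W:=\ell^Cn^{2/3}$ of $\overline{ox}$.

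By (E1), the endpoints of $\gamma$ are within $\ell$ of $o$ and $x$. The orthogonal projection of the connected set $\overline\gamma$ on the line $\R x$ therefore comes within $\ell$ of every point of $\overline{ox}$. Hence $d_H(\overline\gamma,\overline{ox})\le W+\ell$. The theorem follows from \eqref{eq:F}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rays}]
Every vertex of $\Hh$ equals $q(x)$ for some $x$ with rational coordinates. Moving the origin to $x$ changes $q_k/\|q_k\|$ by $O(1/\|q_k\|)$. So it suffices to treat geodesics that start at $q(o)$.

By \eqref{eq:F}, almost surely $\mathsf F_{n,\log^2n}$ occurs for all large integers $n$. Then, for all vertices $v$ of large norm, every geodesic from $o$ to $v$ stays within distance $\|v\|^{2/3}\log^C\|v\|$ of $\overline{ov}$.

Let $(q_0,q_1,\dots)$ be a semi-infinite geodesic from $q(o)$. Since $V$ is locally finite, $\|q_k\|\to\infty$. Given a large $k$, put $k_0:=k$, and let $k_{j+1}$ be the first index after $k_j$ with $\|q_{k_{j+1}}\|\ge2\|q_{k_j}\|$. Then $\|q_{k_{j+1}}\|\le3\|q_{k_j}\|$, and $q_{k_j}$ lies on a geodesic from $o$ to $q_{k_{j+1}}$. It follows that
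\[
\Big\|\frac{q_{k_j}}{\|q_{k_j}\|}-\frac{q_{k_{j+1}}}{\|q_{k_{j+1}}\|}\Big\|\le\frac{C'\log^C\|q_{k_j}\|}{\|q_{k_j}\|^{1/3}}.
\]
Sum over $j\ge0$, using $\|q_{k_j}\|\ge2^j\|q_k\|$ and $q_{k_j}/\|q_{k_j}\|\to\hat x$, and increase $C$.
\end{proof}

\end{document}
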